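\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\vv}{\br v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sF}{\mathsf F}
\newcommand{\sU}{\mathsf U}
\newcommand{\sw}{\mathsf w}
\newcommand{\QM}{Q_{\rm M}}
\newcommand{\gc}{g_{\rm c}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Blow-up for a non-cutoff Boltzmann equation]{Finite-time blow-up for a non-cutoff Boltzmann equation with soft potentials}
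\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the three-dimensional, spatially inhomogeneous, non-cutoff Boltzmann equation whose mass density becomes infinite in finite time. For every $\gamma\in(-3,0]$ and $s\in(0,1)$, the collision kernel is the standard one, $|v-v_*|^\gamma b(\cos\theta)$ with $b\approx\theta^{-2-2s}$, plus a nonnegative, smooth, compactly supported function of $|v-v_*|$ and $\cos\theta$. The initial datum is smooth and compactly supported.

The singularity does not come from the Euler equations. It is modeled on an exactly self-similar solution in which the velocity scale is fixed and $f$ itself is unbounded. This solution consists of converging beams that keep each other cold by evaporation.
\end{abstract}

\maketitle

\section{Introduction}

We study the Boltzmann equation for the phase-space density $f(t,x,v)\geq0$ of a monatomic gas, with $x,v\in\R^3$:
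\be\label{e.boltz}
(\partial_t+v\cdot\nabla_x)f=Q(f,f),\qquad
Q(f,g)=\int_{\R^3}\int_{\mathbb S^2}B\,[f(v_*')g(v')-f(v_*)g(v)]\dd\sigma\dd v_*.
\ee
Collisions are elastic. With $z=v-v_*$,
\[
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad \cos\theta=\sigma\cdot\frac z{|z|},
\]
and $B=B(|z|,\cos\theta)\geq0$. The standard non-cutoff kernels for soft potentials and Maxwell molecules are
\be\label{e.sharp}
B^\sharp=|z|^\gamma b(\cos\theta),\qquad b(\cos\theta)\approx\theta^{-2-2s},\qquad \gamma\in(-3,0],\quad s\in(0,1).
\ee

The large-data theory of \eqref{e.boltz} is conditional. When $\gamma+2s\in[0,2]$, solutions stay smooth as long as
\be\label{e.hydro}
\sup_{t,x}\int_{\R^3}(1+|v|^2)f(t,x,v)\dd v<\infty,
\ee
by work of Imbert--Silvestre \cite{IS} and Henderson--Snelson--Tarfulea \cite{HSTlower}. In \cite{HST}, Henderson, Snelson and Tarfulea obtained a continuation criterion for all $\gamma\in(-3,0)$ and $s\in(0,1)$, which adds a weighted $L^p_v$ bound when $\gamma+2s\leq0$. The question behind these results is whether such bounds can fail. Our aim is to show that they can, for every $\gamma$ and $s$ in \eqref{e.sharp}, once the kernel is changed by a smooth, compactly supported function.

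\subsection{Main results}

Let $\cS$ be the set of smooth functions on $\R^6$ all of whose derivatives, multiplied by any power of $\vv=\sqrt{1+|v|^2}$, tend to zero at infinity. We call a kernel \emph{regular} if it belongs to $C_c^\infty((0,\infty)\times[-1,1])$.

\begin{theorem}\label{t.main}
Let $B^\sharp$ be as in \eqref{e.sharp}. There are a regular kernel $B^\flat\geq0$ and a smooth solution $f\geq0$ of \eqref{e.boltz} on $[0,1)\times\R^6$, with $B=B^\sharp+B^\flat$, such that $f(0)\in C_c^\infty(\R^6)$, $f(t)\in\cS$ for $t<1$, and
\[
f(t,x,v)\leq\frac{C}{1-t}\vv^{-6}\ \text{ everywhere},\qquad
f(t,x,v)\geq\frac c{1-t}\ \text{ for }|x|\leq1-t,\ |v|\leq1,
\]
for some $c,C>0$. In particular, the mass and energy densities at $x=0$ are comparable to $(1-t)^{-1}$.
\end{theorem}

The kernel in Theorem \ref{t.main} satisfies
\be\label{e.comp}
B\approx|z|^\gamma\theta^{-2-2s},
\ee
and it equals $B^\sharp$ for all small and all large relative speeds. The equation conserves mass, momentum and energy, satisfies the $H$-theorem, and is invariant under rotations and Galilean transformations. No argument that uses only these properties can therefore prove \eqref{e.hydro}. To our knowledge, no singularity had been constructed for the inhomogeneous non-cutoff equation in three dimensions in the range \eqref{e.sharp}.

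The theorem does not decide the case $B=B^\sharp$, and the implied constants in \eqref{e.comp} are very large.

We deduce Theorem \ref{t.main} from the existence of an exactly self-similar solution.

\begin{theorem}\label{t.profile}
There are a regular kernel $B\geq0$ and a continuous function $F_*>0$ on $\R^6$ such that
\[
f(t,x,v)=\frac1{1-t}F_*\Big(\frac x{1-t},v\Big)
\]
solves \eqref{e.boltz} along characteristics for $t<1$. The profile $F_*(y,v)$ is invariant under simultaneous orthogonal transformations of $y$ and $v$, is bounded by $C\br y^{-1}$, and decays faster than any power of $|v|$, uniformly in $y$.
\end{theorem}

\subsection{Proof ideas}

Consider a steady radial stream falling toward the origin at a large speed $V$. At the point $x=-re_3$, write $v=Ve_3+w$ with $w=(w_\perp,w_3)$, and set $f=Vr^{-1}g(\tau,w)$ with $\tau=-\log r$. As $V\to\infty$, \eqref{e.boltz} formally becomes the \emph{beam equation}
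\be\label{e.beam}
\partial_\tau g+\cD g=Q(g,g),\qquad \cD=1+w_\perp\cdot\nabla_{w_\perp}.
\ee
The operator $\cD$ compresses and heats the gas. A nonzero steady state of \eqref{e.beam} corresponds to $f\approx1/r$, so it requires collisions that keep raising the phase-space density.

We achieve this with several narrow Maxwellian beams, centered at distant points of the $w_3$-axis. Two different beams interact only when the relative speed lies in a thin shell. The shell is shaped so that it selects particles in the tails of the beams and scatters them far away. This removes the hottest particles, and collisions within each beam restore a colder Maxwellian. The masses, velocities and temperatures of the beams then obey a system of ODEs that we can design.

The resulting steady state is singular at all times. To reach it from bounded data, the particles that arrive before the blow-up time must leave it and disperse. We therefore need an orbit of \eqref{e.beam} from the steady state to the vacuum. For the solution to be self-similar and smooth in time, this orbit should leave at an integer rate, which we take to be $2$. One parameter in the kernel tunes this rate. A second produces a small thrust, which cancels the braking of the stream by its own pressure.

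The orbit is provided by our key result, Proposition \ref{p.key}. The hardest part is to drive the beams to the vacuum while keeping control of the solution. When the temperature rises, a further shell becomes active and emits a small pulse of particles. The compression amplifies the pulse and carries it to a distance from which it destroys the beams by grazing collisions. Because these collisions are grazing, the scattered gas stays under the control of a maximum principle.

Given Proposition \ref{p.key}, we pass to finite $V$ by Newton's method. We work with functions that are holomorphic in time, which prevents a loss of derivatives. We then add $\eps B^\sharp$ to the kernel. This singular perturbation can be absorbed because high derivatives decay in self-similar variables. Multiplying $f$ by $\eps$ gives Theorem \ref{t.main}.

\subsection{Comment about kinetic vs.\ hydrodynamic singularities}

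Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} (for the Landau equation) and Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} (for the cutoff Boltzmann equation) constructed singularities from imploding solutions of the Euler equations. In those solutions the velocity scale diverges while $f$ stays bounded, and one needs $\gamma>\sqrt3$. Golding, Henderson and Silvestre \cite{GHS} showed that the known Euler implosions cannot be used below this threshold, and left open the possibility of a kinetic mechanism. Our solutions are of this second kind: the Knudsen number does not tend to zero, and $f$ is far from any local Maxwellian. The rate $(1-t)^{-1}$ is the same as the lower bound proved in \cite{GHS} for the standard kernels.

\subsection{Related work}

For spatially homogeneous solutions, monotonicity of the Fisher information excludes blow-up for the Landau equation \cite{GS} and for a large class of Boltzmann kernels \cite{ISV}. Certain self-similar singularities are excluded in \cite{BGS} under decay assumptions on the profile. Blow-up is known if the loss term is removed \cite{ACI}, and for a perturbation of the Landau operator that does not conserve mass \cite{Chen}. Homoenergetic solutions, whose mean velocity grows linearly in $x$, can also be singular \cite{CGN}.

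The plan of building a machine, including a delayed switch, into an admissible nonlinearity comes from Tao's work on the averaged Navier--Stokes equation \cite{Tao}. Here the only freedom is the choice of a cross section. Evaporative cooling is a standard technique in atomic physics; see \cite{MMDCCD} for its use on beams. There the fast particles are removed by an external field, whereas here they are removed by the gas itself.

\subsection{Notation}

We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of the large or small parameter under discussion, and $A\approx B$ if also $B\lesssim A$. Functions of $(x,v)$ are invariant under the simultaneous action of $O(3)$. Functions of $w$ are invariant under the action of $O(2)$ on $w_\perp$. A label on a kernel carries over to the objects built from it, and several subscripts denote a sum, as in $Q_{\rm et}=Q_{\rm e}+Q_{\rm t}$.

\subsection{Organization of the paper}

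Section \ref{s.prelim} collects facts about the collision operator. Section \ref{s.profile} states Proposition \ref{p.key} and deduces Theorem \ref{t.profile}. Section \ref{s.noncutoff} proves Theorem \ref{t.main}, and Section \ref{s.key} proves Proposition \ref{p.key}. The system of ODEs is analyzed in Appendix \ref{s.ode}.

\section{Preliminaries}\label{s.prelim}

The value of $Q(f,f)$ does not change if we \emph{fold} $B$, that is, replace it by $(B(\theta)+B(\pi-\theta))1_{\theta\leq\pi/2}$. If $\Phi(z)=\int B\dd\sigma$ is finite, then $Q=Q^+-Q^-$ with $Q^-(f,g)=g\,\Phi*f$. Carleman's representation reads
\be\label{e.carleman}
\begin{split}
Q^+(f,g)(v)&=\iint\frac{4B}{|p-p_*|}\,\delta\big((v-p)\cdot(v-p_*)\big)f(p_*)g(p)\dd p\dd p_*=\int K_f(v,h)g(v+h)\dd h,\\
K_f(v,h)&=\frac4{|h|}\int_{\xi\perp h}f(v+\xi)\frac B{|z|}\dd\xi,\qquad |z|^2=|h|^2+|\xi|^2,\quad \sin\frac\theta2=\frac{|h|}{|z|}.
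\end{split}
\ee
A change of variables gives
\be\label{e.const}
Q^+(f,1)=\Phi^{\cos}*f,\qquad Q^+(1,g)=\Phi^{\sin}*g,\qquad \Phi^{\cos}(z)=\int_{\mathbb S^2}\frac{B(|z|/\cos\frac\theta2,\cos\theta)}{\cos^3\frac\theta2}\dd\sigma,
\ee
where $\Phi^{\sin}$ has $\sin\frac\theta2$ in place of $\cos\frac\theta2$. Both functions have the same integral as $\Phi$. Set $\Gamma=\Phi^{\cos}-\Phi$. For $g\geq0$, the propagator of the linear equation $\partial_\tau u+\cD u=Q(g,u)$ preserves positivity. Over a time interval of length $t$, its norm is at most
\be\label{e.prop}
e^t\ \text{ on }L^1,\qquad \exp\Big(-t+\int\sup_w\Gamma*g\dd\tau\Big)\ \text{ on }L^\infty.
\ee

For a regular kernel, we write the linearization at $f$ as $\cK_fu-(\Phi*f)u$, where
\[
\cK_fu=Q^+(f,u)+Q^+(u,f)-f\,\Phi*u.
\]
Suppose that $B=0$ for $|z|\geq\ell_0$ and that $f$ is continuous. By \eqref{e.carleman}, $\cK_f$ has an integral kernel that is continuous for $h\neq0$ and bounded by $C|h|^{-1}1_{|h|\leq\ell_0}\sup_{B_{\ell_0}(v)}|f|$. In particular, $\cK_f$ maps bounded sets of $L^\infty$ to locally equicontinuous sets.

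Let $\QM$ be the operator with $B=1/4\pi$. Its gain term is symmetric in its two arguments.

\begin{lemma}\label{l.maxwell}
Let $q\geq4$, and let $\cM$ be a Maxwellian of mass $\rho$.
\begin{enumerate}
\item[(a)] The contribution of $|p_*|\leq|p|$ to $\QM^+(\br\cdot^{-4},\br\cdot^{-q})$ is $\lesssim\vv^{-q}$.
\item[(b)] $\vv^q\QM^+(\cM,\br\cdot^{-q})\to2\rho/(q-1)$ as $|v|\to\infty$, locally uniformly in $\cM$.
\item[(c)] Let $\partial_\tau u=\QM(\cM,u)+\QM(u,\cM)$ and $|u|\lesssim\vv^{-7}$ for $\tau\leq0$. If $u$ has zero mass, momentum and energy, then $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{e.carleman}, integrate first over $p$. This gives $|v-p_*|^{-1}$ times an integral over a plane through $v$. In (a) we have $|p|\geq|v|/\sqrt2$ and $|p-p_*|\geq|p-v|$, so the plane integral is $\lesssim\vv^{1-q}$. The integral in $p_*$ gives another factor $\vv^{-1}$. In (b) we may assume $|p_*|\leq|v|^{1/2}$, by (a), and the limit is $\frac\rho\pi\int_{\R^2}\br\xi^{-q-1}\dd\xi$.

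In (c), the traceless second moments of $u$ are bounded and decay at the rate $\rho/2$, so they vanish. Hence $A=\sup_{\tau,\xi}|\hat u|/|\xi|^3$ is finite. Bobylev's formula \cite{Bob} expresses the Fourier transform of $\QM^+(\cM,u)$ as the spherical average of $\hat\cM(\xi^-)\hat u(\xi^+)$, where $\xi^\pm=(\xi\pm|\xi|\sigma)/2$. The average of $2\cos^3\frac\theta2$ is $4/5$, so Duhamel's formula gives $A\leq\frac45A$.
\end{proof}

\section{Self-similar solutions: Theorem \ref{t.profile}}\label{s.profile}

\subsection{An orbit of the beam equation}

Let
\[
\cT E(\eta,w)=\int_0^1E(t\eta,tw_\perp,w_3)\dd t.
\]
This is the inverse of $\eta\partial_\eta+\cD$ on bounded functions. If $H=\cT Q(H,H)$, then $H(\eta e^\tau,\cdot)$ solves \eqref{e.beam} for each $\eta$. We now state our key result, whose proof is postponed to Section \ref{s.key}.

\begin{proposition}\label{p.key}
There are regular kernels $B^\lambda$, affine in $\lambda\in\R^2$, and a point $\lambda_*$ with the following properties. For $\lambda$ near $\lambda_*$, we have $B^\lambda\geq0$ and $B^\lambda(1,\cdot)>0$. With $Q=Q^{\lambda_*}$:
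\begin{enumerate}
\item[(i)] For some $\delta_0>0$, there is a bounded continuous solution of $H=\cT Q(H,H)$ on $\{|\operatorname{Im}\eta|<\delta_0(1+|\eta|)\}\times\R^3$. It is holomorphic in $\eta$, positive for real $\eta$, and tends to zero as $|\eta|+|w|\to\infty$.
\item[(ii)] There is a pair $\mathsf g$ of real linear functionals, continuous under locally uniform convergence near $\{\eta=0\}$, such that the following holds. If $u$ is bounded, continuous, and holomorphic in $\eta$ on a disc centered at $0$, and
\[
u=\cT\big(Q(H,u)+Q(u,H)+\lambda'\cdot\partial_\lambda Q^\lambda(H,H)\big),\qquad\mathsf g(u)=0,
\]
then $u=0$ and $\lambda'=0$.
\end{enumerate}
\end{proposition}

\subsection{The transport operator at large speed}

Let $\zeta=1-t$, and rescale $x$ so that the transport operator is $-\partial_\zeta+V^{-1}v\cdot\nabla_x$. Its inverse is
\[
\cT_VE(\zeta,x,v)=\int_0^\infty E(\zeta+\tau,x-\tau v/V,v)\dd\tau.
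\]
Fix a small $\delta>0$ and set $\varrho=|\zeta|+|x|$. Let $Z_j$ consist of the continuous functions on $\{|\arg\zeta|<\delta/\sqrt V\}\times\R^6$ that are holomorphic in $\zeta$, real for real $\zeta$, and homogeneous of degree $-j$ in $(\zeta,x)$, with $\|f\|=\sup\varrho^j|f|<\infty$. At $x=-re_3$ we write
\[
f=r^{-j}\hat f(\eta,w),\qquad \eta=\sqrt V(\zeta/r-1),\qquad w=v-Ve_3,
\]
and we regard $x=0$ as $\eta=\infty$. As $V\to\infty$, the range of $(\eta,w)$ converges locally to $\Omega=\{|\operatorname{Im}\eta|<\delta\}\times\R^3$. A bounded family $f_V\in Z_j$ is \emph{tight} if
\[
\lim_{L\to\infty}\limsup_{V\to\infty}\sup_{|\eta|+|w|>L}\varrho^j|f_V|=0.
\]

\begin{lemma}\label{l.transport}
The operators $\cT_V:Z_2\to Z_1$ are bounded uniformly in $V$. Let $E_V\in Z_2$ be tight.
\begin{enumerate}
\item[(a)] For each $\eps>0$ there is a compact set $\mathcal C\subset\Omega$ such that $\|\cT_V|E_V|\|\leq\eps+C\sup_{\mathcal C}|\hat E_V|$ for large $V$.
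\item[(b)] The family $\cT_VE_V$ is tight. If $\hat E_V\to E$ locally uniformly in $\Omega$, then $\widehat{\cT_VE_V}\to\cT E$ in the same sense.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho(\tau)$ be the value of $\varrho$ along the characteristic. If $|v|\leq2V$, then $\varrho(\tau)\gtrsim\varrho+\tau$. If $|v|>2V$, the same is true except where $|x-\tau v/V|<|x|/2$. There $\tau\geq V|x|/2|v|$, so this set contributes $\lesssim(|\zeta||v|/V+|x|)^{-1}$ to $\int\varrho(\tau)^{-2}\dd\tau$. This proves boundedness.

For the other claims we may thus discard the part of $E_V$ where $|\eta|+|w|>L$. Then $|v|\leq2V$, and the times $\tau\notin[\eps\varrho,\varrho/\eps]$ contribute $O(\eps)$. At the remaining times $|\arg(\zeta+\tau)|\leq(1-\eps/2)\delta/\sqrt V$, which gives (a).

Suppose that at a time $\tau\leq\varrho/\eps$ the characteristic has radius $r'$ and satisfies $|\eta|+|w|\leq L$. Then $\zeta=r'-\tau+O(Lr'/\sqrt V)$ and $|x|=|r'-\tau|+O(Lr'/V)$. Since $r'\lesssim\varrho/\eps$, this forces $r'-\tau\gtrsim\eps r'$, and so the starting point has $|\eta|+|w|\lesssim L/\eps$. This proves tightness. Finally, start from bounded $(\eta,w)$ and set $t=r/(r+\tau)$. The characteristic has radius $(1+O(V^{-1}))r/t$ and coordinates $(t\eta,tw_\perp,w_3)+O(V^{-1/2})$, which gives the convergence.
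\end{proof}

\subsection{Proof of Theorem \ref{t.profile}}

Define the tight family $f_0\in Z_1$ by $\hat f_0=e^{-\eta^2/V}H$. Lemma \ref{l.transport}(b), used with $2\delta$ in place of $\delta$, shows that
\be\label{e.resid}
\|f_0-\cT_VQ(f_0,f_0)\|\to0.
\ee
Write $\cK=\cK_{f_0}$ and $\nu=\Phi*f_0$. We claim that, for large $V$, the map
\be\label{e.linV}
(u,\lambda')\mapsto\Big(u-\cT_V\big(\cK u-\nu u+\lambda'\cdot\partial_\lambda Q^\lambda(f_0,f_0)\big),\ \mathsf g(\hat u)\Big)
\ee
has a uniformly bounded inverse on $Z_1\times\R^2$.

Since $H$ is positive for real $\eta$ and small at infinity, we have $\operatorname{Re}\nu\geq-\eps_0/\varrho$, where $\eps_0\to0$ as $\delta\to0$. If $u=\cT_V(E-t\nu u)$ with $t\in[0,1]$, integration along characteristics gives $|u|\leq\cT_V(|E|+\eps_0|u|/\varrho)$. Hence $\|u\|\leq2\|\cT_V|E|\|$ once $\delta$ is fixed small enough. The functions $\cK u$ with $\|u\|\leq1$ are tight. By Section \ref{s.prelim} and Cauchy's estimates, they are also locally equicontinuous in $\Omega$. Lemma \ref{l.transport}(a) now gives
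\be\label{e.fred}
\|u\|\lesssim\|u-t\cT_V(\cK-\nu)u\|+\sup_{\mathcal C}|\widehat{\cK u}|,\qquad t\in[0,1].
\ee
The last term is a compact seminorm. These operators are therefore semi-Fredholm, and by homotopy in $t$ the map \eqref{e.linV} has index zero.

If the claim fails, there are $V\to\infty$ and $(u_V,\lambda'_V)$ of norm one whose images tend to zero. Along a subsequence, $\lambda_V'$ converges and $\widehat{\cK u_V}$ converges locally uniformly. By Duhamel's formula with the factor $\exp(-\int\nu)$ and the convergence of the characteristics, $\hat u_V$ also converges locally uniformly. The limits vanish, by Proposition \ref{p.key}(ii). This contradicts \eqref{e.fred}.

By \eqref{e.resid} and the inverse function theorem, there is a solution of $f=\cT_VQ^\lambda(f,f)$ with $\|f-f_0\|+|\lambda-\lambda_*|\to0$. Let $\zeta$ be real. Given $\eps$, for large $V$ the function $f$ is positive within distance $\ell_0$ (in $v$) of any point where $\varrho|f|\geq\eps$. On $\{f<0\}$ we therefore have $-Q^\lambda(f,f)\lesssim\eps\varrho^{-2}\|f_-\|$, where $f_-$ is the negative part. Integrating along characteristics gives $\|f_-\|\lesssim\eps\|f_-\|$, so $f\geq0$.

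Fix a large $V$ and set $F_*(y,v)=f(1,y/V,v)$. The quantity $\beta(L)=\sup_{|v|\geq L}\varrho|f|$ satisfies $\beta(L+\ell_0)\lesssim\beta(L)^2$, and $\beta(2V)$ is small. This gives the decay in $v$.

It remains to prove strict positivity. By Duhamel's formula, $F_*(y,v)>0$ whenever $Q^+(F_*,F_*)(\cdot,v)$ is positive somewhere on the segment from $y$ to $-v$. If $F_*(y,\cdot)>0$ on a ball of radius $L\geq1$, collisions with $|z|=1$ make it positive on the concentric ball of radius $\sqrt{L^2-1/4}+1/2$, and hence everywhere. This applies to all $y$ in an open set $O$. For any other $y$, the set of $v$ whose segment meets $O$ contains large balls. Thus $F_*>0$. \qed

\section{Non-cutoff kernels and compactly supported data: Theorem \ref{t.main}}\label{s.noncutoff}

In this section, $\lambda_*$ denotes the parameter found in the proof of Theorem \ref{t.profile}. Set $f=\eps(1-t)^{-1}F(\tau,y,v)$, with $\tau=-\log(1-t)$ and $y=x/(1-t)$. Equation \eqref{e.boltz} with the kernel $B^\sharp+\eps^{-1}B^\lambda$ becomes
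\be\label{e.sim}
\partial_\tau F+F+(y+v)\cdot\nabla_yF=Q^\lambda(F,F)+\eps Q^\sharp(F,F).
\ee
Let $X$ be the space of continuous functions with $\vv^6u\to0$ at infinity in $\R^6$, with norm $\|u\|=\sup\vv^6|u|$. It suffices to find a global solution of \eqref{e.sim} that starts in $C_c^\infty$ and stays close to $F_*$ in $X$. Let $\cR_\eps(F,\lambda)$ be the time-$S$ map of \eqref{e.sim}, and let $\sU$ and $\mathsf V$ be the derivatives of $\cR_0$ in $F$ and $\lambda$ at $(F_*,\lambda_*)$.

\subsection{The linearized flow}

\begin{lemma}\label{l.U}
There is $S\geq6$ such that $\sU$ is the sum of an operator of norm at most $1/8$ and a finite-rank operator with range in $C_c^\infty$, and such that $(u,\lambda')\mapsto u-\sU u-\mathsf V\lambda'$ maps onto $X$.
\end{lemma}

\begin{proof}
The first claim follows from a classical argument in neutron transport theory \cite{Vidav}. Expand the linearized semigroup in powers of $\cK=\cK_{F_*}$ around the damped transport semigroup $\sU_0(\tau)$, whose norm is at most $e^{-\tau}$. In operator norm, $\cK$ is a limit of operators whose kernels are continuous and compactly supported in $(y,v,h)$. For such kernels, the substitution $p\mapsto-p+e^{-\tau}(y+p)$ in the intermediate velocity shows that $\cK\sU_0(\tau)\cK$ has a continuous, compactly supported kernel on $\R^6\times\R^6$. Hence $\cK\sU_0(\tau)\cK$ is compact for $\tau>0$, and so are all the terms of order at least two. The first two terms have norm $\lesssim(1+S)e^{-S}$. This proves the first claim for all large $S$.

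It follows that the generator $\mathsf L$ has finitely many eigenvalues $\mu$ on the imaginary axis. Choose $S$ with $e^{S\mu}\neq1$ for the nonzero ones. The range in the second claim is closed. A functional that annihilates it is fixed by $\sU$, and hence by the whole semigroup. It therefore annihilates $\mathsf Lu+\lambda'\cdot\partial_\lambda Q^\lambda(F_*,F_*)$ for all $u$ in the domain of $\mathsf L$ and all $\lambda'$.

Now let $E$ be the $O(3)$-average of $P(y)e^{-|y|^2}\varphi(v)$, where $P$ is a polynomial and $\varphi\in C_c$. Then $\zeta^{-2}E(Vx/\zeta,v)\in Z_2$. The map \eqref{e.linV} remains invertible when $f_0$ is replaced by the exact solution, so $E$ has the form above. The corresponding $u$ lies in $X$ because $F_*$ and $E$ decay rapidly in $v$. Such $E$ span a dense subspace, so the functional is zero.
\end{proof}

\subsection{Estimates for $Q^\sharp$}

Let $a=2/(1-s)$ and $|u|_q=\sup\vv^q|u|$. For a multi-index $\alpha=(\alpha_y,\alpha_v)$, define
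\[
(J_ku)_\alpha=A^{|\alpha_y|}\vv^{6+a(k-|\alpha|)}\partial^\alpha u\quad(|\alpha|\leq k),\qquad\|u\|_k=\sup|J_ku|,
\]
where $|\cdot|$ is the Euclidean norm and $A=A(k)$ is large. We fold $b$. The next lemma adapts Ole\u\i nik's form of the Bernstein method \cite{Ol} to the collision operator.

\begin{lemma}\label{l.sharp}
Let $F,u\in\cS$. Then $\|Q^\sharp(F,u)\|_k\lesssim\|F\|_k\|u\|_{k+2}$. If $F\geq0$ and $k\geq3$, then at a maximum point of $|J_ku|$,
\be\label{e.bern}
J_ku\cdot J_kQ^\sharp(F,u)\lesssim\|F\|_k\|u\|_k^2.
\ee
When $u=F$, the right-hand side can be replaced by $\|F\|_{k-1}\|F\|_k^2$. The same bounds hold, uniformly in $n$, when $b$ is replaced by the integrable kernel $b_n=\min(b,n/\theta)$.
\end{lemma}

\begin{proof}
By \eqref{e.carleman} and \eqref{e.const},
\[
Q^\sharp(g,u)=\int K_g(v,h)[u(v+h)-u(v)]\dd h+Cu\,(|\cdot|^\gamma*g).
\]
The kernel $K_g$ is even in $h$, and $|K_g|\lesssim|h|^{-3-2s}\int_{\xi\perp h,\,|\xi|\geq|h|}|g(v+\xi)||\xi|^{1+\gamma+2s}\dd\xi$. If $|v+h|\leq|v|/2$, the plane $v+h^\perp$ lies at distance at least $|v|/3$ from the origin. Hence, for $q\geq6$,
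\be\label{e.K}
\int_{r\leq|h|\leq2r}|K_g|\dd h\lesssim|g|_6\vv^{2s}r^{-2s},\qquad|K_g|\lesssim|g|_q\vv^{-q}\ \text{ if }|v+h|\leq\tfrac{|v|}2,\ |v|\geq1.
\ee
The first bound is as in \cite[Lemma 4.3]{Sil}. Splitting the integral at $|h|=r_v:=\frac12\vv^{-1/(1-s)}$ gives
\be\label{e.Qsharp}
|Q^\sharp(g,u)|_q\lesssim|g|_6\big(|u|_{q+a}+|\nabla_v^2u|_q\big)+|g|_q|u|_6.
\ee
Together with Leibniz's rule, this proves the first claim. It also bounds the terms $Q^\sharp(\partial^\beta F,\partial^{\alpha-\beta}u)$ in \eqref{e.bern} with $|\beta|\geq2$.

Let $Y=J_ku$, and at the maximum point set $\mathfrak D=\int_{|h|\leq\vv/2}K_F|Y(v+h)-Y(v)|^2\dd h$. For $\beta=0$, the region $|h|>\vv/2$ is controlled by \eqref{e.K}. On the other region, maximality gives
\[
Y\cdot\int K_F[Y(v+h)-Y(v)]\dd h\leq-\tfrac12\mathfrak D.
\]
By the Cauchy--Schwarz inequality and the evenness of $K_F$, commuting with the weights costs $C\|u\|_k(|F|_6\mathfrak D)^{1/2}+C|F|_6\|u\|_k^2$.

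For $|\beta|=1$, the region $|h|>r_v$ is treated as in \eqref{e.Qsharp}. On the other region, by evenness, we may replace the increment of $\varphi=\partial^{\alpha-\beta}u$ by $\int_0^1h\cdot[\nabla\varphi(v+th)-\nabla\varphi(v)]\dd t$. Since $F\geq0$, we have $|\partial^\beta F|^2\lesssim\|F\|_2\vv^{-6}F$, and so $|K_{\partial^\beta F}|^2\lesssim\|F\|_2K_{\br\cdot^{-6}}K_F$. Moreover, $\theta b$ and $\theta b_n$ are nonincreasing in $\theta$ up to a constant factor, so \eqref{e.carleman} gives $K_F(v,h)\lesssim t^2K_F(v,th)$. By Cauchy--Schwarz, the contribution to \eqref{e.bern} is at most
\[
C\|u\|_k\|F\|_2^{1/2}\int_0^1(t^{-1}\mathfrak D)^{1/2}\dd t+C\|F\|_2\|u\|_k^2.
\]
The terms containing $\mathfrak D^{1/2}$ are absorbed by $-\frac12\mathfrak D$. When $u=F$, one factor in each of the products above is bounded by $\|F\|_{k-1}$.
\end{proof}

Let $\mathcal B$ be the set of $(F,\lambda)$ with $0\leq F\in\cS$, $\|F-F_*\|+|\lambda-\lambda_*|\leq\delta$, and $\|F\|_{k+2}\leq N$.

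\begin{lemma}\label{l.flow}
Choose $k$ large, $\delta$ small, $N$ large and $\eps$ small, in this order. For data in $\mathcal B$, equation \eqref{e.sim} has a nonnegative solution in $\cS$ on $[0,S]$ that stays within $C\delta$ of $F_*$ in $X$. It satisfies $\|\cR_\eps\|_{k+2}\leq N/2$ and $\|\cR_\eps-\cR_0\|\leq C_N\eps$. If two points of $\mathcal B$ differ by $(u,\lambda')$ and their images under $\cR_\eps$ differ by $u^+$, then
\be\label{e.LY}
\begin{split}
\|u^+\|_k&\leq\tfrac18\|u\|_k+C_N(\|u\|+|\lambda'|),\\
\|u^+-\sU u-\mathsf V\lambda'\|&\leq C\delta(\|u\|+|\lambda'|)+C_N\eps\|u\|_k.
\end{split}
\ee
\end{lemma}

\begin{proof}
Fix a nonnegative $\bar F\in C_c^\infty$ close to $F_*$, and consider
\[
\partial_\tau u+u+(y+v)\cdot\nabla_yu+(\Phi*\bar F)u=\cK_{\bar F}u+\eps Q^\sharp(F,u)+E,\qquad F\geq0.
\]
We claim that, if $j$ is large and $\eps\|F\|_j$ is small,
\be\label{e.high}
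\tfrac{\rm d}{{\rm d}\tau}\|u\|_j\leq-\tfrac34\|u\|_j+C\|u\|+\|E\|_j.
\ee
To see this, apply $J_j$ and evaluate at a maximum point of $|J_ju|$. The transport terms give the damping $1+|\alpha_y|$ and a commutator of size $O(A^{-1})\|u\|_j$. The term with $Q^\sharp$ is controlled by \eqref{e.bern}, and $\Phi*\bar F\geq0$. The terms that involve $\bar F$ and fewer than $j$ derivatives of $u$ have compact support. By interpolation they are at most $\eps_1\|u\|_j+C\|u\|$, for any given $\eps_1>0$. The same is true of $\cK_{\bar F}\partial^\alpha u$ when $\alpha_v\neq0$, as one sees by approximating the kernel by a smooth one and integrating by parts. There remains the block $Y$ of components with $|\alpha_y|=j$. It contributes $-j|Y|^2+C_0|Y|\|u\|_j\leq C_0^2\|u\|_j^2/4j$, where $C_0$ does not depend on $j$. This proves \eqref{e.high}.

By interpolation on balls, $\|Q^\lambda(u,u')\|_j\lesssim\|u\|\|u'\|_j+\|u\|_j\|u'\|$. Apply \eqref{e.high} to $u=F-\bar F$ with $j=k+2$. As long as $\|u\|$ and $\eps\|F\|_{k+2}$ are small, we get $\|u(\tau)\|_{k+2}\leq e^{-\tau/2}\|u(0)\|_{k+2}+C$. In $X$, the term $\eps Q^\sharp(F,F)$ is then a source of size $C_N\eps$, which closes the bootstrap.

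For the difference $u$ of two solutions $F$ and $\tilde F$, apply \eqref{e.high} with $j=k$, and put $\eps Q^\sharp(u,\tilde F)$ into $E$. In $X$, treat both terms with $Q^\sharp$ as a source of size $C_N\eps\|u\|_k$. This gives \eqref{e.LY}.

Higher norms stay finite by induction, since $\frac{\rm d}{{\rm d}\tau}\|F\|_j\lesssim(1+\|F\|_{j-1})\|F\|_j$. To construct the solution, first replace $b$ by $b_n$. The collision operator is then bounded in each of our norms, the solution is nonnegative, and the estimates above are uniform in $n$. The constant in \eqref{e.Qsharp} for the kernel $b-b_n$ tends to zero, so the difference estimate shows that these solutions converge.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}

By \eqref{e.LY}, $\cR_\eps$ extends to the closure $\overline{\mathcal B}$ of $\mathcal B$ in $\|\cdot\|_k$.

\smallskip\noindent\emph{Step 1: a fixed point of $\cR_\eps$.} Write $\mathsf z=(F-F_*,\lambda-\lambda_*)$. The surjection in Lemma \ref{l.U} has a two-dimensional kernel. Let $\mathsf l$ be a bounded linear map into $\R^2$ that is injective on this kernel, and set
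\[
\Xi(\mathsf z)=\big(\cR_\eps(F,\lambda)-F_*,\ \lambda-\lambda_*+\mathsf l\mathsf z\big).
\]
Let $\mathsf T$ be the derivative of $\Xi$ at $0$ for $\eps=0$. Then $1-\mathsf T$ is invertible, and $\mathsf T=\mathsf S+\mathsf K$, where $\|\mathsf S\|\leq1/8$ and $\mathsf K$ has finite-dimensional range in $C_c^\infty\times\R^2$. The map
\[
\mathsf z\mapsto\Xi(\mathsf z)+\mathsf K(1-\mathsf T)^{-1}(\Xi(\mathsf z)-\mathsf z)=\mathsf S\mathsf z+O(\|\mathsf z\|^2+C_N\eps)
\]
sends $\overline{\mathcal B}$ into itself. It preserves nonnegativity because the correction to $\Xi$ is $O(\delta)$ and is supported in a fixed compact set, on which $F_*$ is bounded below. By \eqref{e.LY}, it is a contraction for $\|\cdot\|+\sqrt\eps\|\cdot\|_k$. Since $1+\mathsf K(1-\mathsf T)^{-1}=(1-\mathsf S)(1-\mathsf T)^{-1}$ is invertible, its fixed point is also fixed by $\Xi$. We obtain $\cR_\eps(F_\eps,\lambda_\eps)=F_\eps$ with $\|F_\eps-F_*\|+|\lambda_\eps-\lambda_*|\leq C_N\eps$. From now on $\lambda=\lambda_\eps$.

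\smallskip\noindent\emph{Step 2: compactly supported data.} Choose $\mu\in(1/2,1)$ so that the spectrum of $\sU$ avoids the circle of radius $\mu$. Let $P$ be the spectral projection for the exterior of this circle; it has finite rank. Pass to an equivalent norm in which $\|\sU\|<\mu$ on $\ker P$ and $\|\sU^{-1}\|<1/\mu$ on $PX$. Choose a linear map $\iota:PX\to C_c^\infty$, close to the inclusion, with $P\iota=1$. Next fix $\delta$, and set $\beta=c\delta$ with $c$ small. Choose a nonnegative $F^0\in C_c^\infty$ with $\|F^0-F_*\|\leq c\beta$. Finally fix $N$ and $\eps$.

Given $\alpha_n\in PX$ with $\|\alpha_n\|\leq\beta\mu^n$ for $n\geq0$, define
\[
\tilde F^n=F^n+\iota\big(\alpha_n-P(F^n-F_\eps)\big),\qquad F^{n+1}=\cR_\eps(\tilde F^n,\lambda_\eps),\qquad u_n=\tilde F^n-F_\eps.
\]
Thus $Pu_n=\alpha_n$. Induction with \eqref{e.LY} shows that $(\tilde F^n,\lambda_\eps)\in\mathcal B$ and
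\[
\|(1-P)u_n\|+\sqrt\eps\|u_n\|_k\leq\beta\mu^n,\qquad\|P(F^{n+1}-F_\eps)-\sU\alpha_n\|\leq(C\delta+C_N\sqrt\eps)\beta\mu^n.
\]
Hence $\alpha_n\mapsto\alpha_n+\sU^{-1}\big(\alpha_{n+1}-P(F^{n+1}-F_\eps)\big)$ is a continuous self-map of a product of finite-dimensional balls. By the Schauder--Tychonoff theorem, it has a fixed point. For this choice, $\tilde F^n=F^n$ for all $n\geq1$. The solution of \eqref{e.sim} with datum $\tilde F^0\in C_c^\infty$ is therefore global and stays within $C\delta$ of $F_*$. Since $F_*>0$, this proves the theorem with $B^\flat=\eps^{-1}B^{\lambda_\eps}$. \qed

\section{The main construction: Proposition \ref{p.key}}\label{s.key}

\subsection{A finite-dimensional model}

There are six beams, labeled $i=(a,j)$ in lexicographic order, where $a\in\{1,2,3\}$ is the \emph{group} and $j\in\{0,1\}$. Let $n_i=n_a$, with $(n_1,n_2,n_3)=(3,3,2)$, and set
\[
A=\begin{pmatrix}0&2/3&1/3\\2/3&0&1/3\\1/2&1/2&0\end{pmatrix}\otimes\begin{pmatrix}2/3&1/3\\1/3&2/3\end{pmatrix},\qquad c_{ij}=\frac{A_{ij}}{n_j},\qquad\epsilon_{ij}=\operatorname{sign}(i-j).
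\]
The matrix $c$ is symmetric and vanishes within groups. For $m=(\rho_i,U_i,T_i)_i$, let $\cM_i$ be the Maxwellian with mass $\rho_i$, mean $U_ie_3$ and temperature $T_i$.

Fix a random variable $Y$ with a smooth density supported in $[1,2]$. Let $\mathcal J$ be convolution with the law of a horizontal jump of length $\sigma_0Y$ in a uniformly distributed direction. Let $\phi,\psi,\psi_1\in C_c^\infty(\R)$ be even, let $\psi_2\in C_c^\infty(\R)$ be odd, and set $\psi^\lambda=\psi+\lambda_1\psi_1+\lambda_2\psi_2$. Define
\begin{gather*}
\nu_i=\sum_jc_{ij}\int\phi(w_3-w_{*3})\cM_j(w_*)\dd w_*,\qquad
\omega_i=\sum_jc_{ij}\int\psi^\lambda(\epsilon_{ij}(w_3-w_{*3}))\cM_j(w_*)\dd w_*,\\
\mathcal E_i=-\cD\cM_i-\nu_i\cM_i+\omega_i(\mathcal J-1)\cM_i.
\end{gather*}
The three terms of $\mathcal E_i$ describe compression, evaporation and heating. Our model is $\dot m=\sF(m,\lambda)$, where $\sF$ is defined by requiring that $\mathcal E_i-\partial_m\cM_i\cdot\sF$ have zero mass, momentum and energy.

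The field $\sF$ is tangent to the subspace $\Sigma$ on which $\rho_i/n_i$, $U_i$ and $T_i$ do not depend on $i$. It is invariant under a common shift of the $U_i$, whose direction we denote by $\mathsf e$. An integration by parts shows that
\be\label{e.I}
\mathsf I(m)\cdot\sF=0,\qquad\text{where }\ \mathsf I(m)\cdot\dot m=\sum_i\rho_i\dot U_i/T_i.
\ee
The drift along $\mathsf e$ is therefore decided at the next order. Let $G_i$ be the Chapman--Enskog correction, that is, the solution with zero mass, momentum and energy of
\be\label{e.CE}
-\QM(\cM_i,G_i)-\QM(G_i,\cM_i)=\mathcal E_i-\partial_m\cM_i\cdot\sF.
\ee
The \emph{thrust} is $\mathsf a(m,\lambda)=\sum_i\int G_i\big(\partial_3\nu_i-T_i^{-1}(w_3-U_i)\nu_i\big)\dd w$. The following lemma is proved in Appendix \ref{s.ode}.

\begin{lemma}\label{l.ode}
We can choose $\sigma_0$ and the functions above, with $\phi\geq0$ and $\psi^\lambda\geq0$ for small $\lambda$, so that the following hold.
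\begin{enumerate}
\item[(i)] A point $m_*\in\Sigma$ with $U=0$ and $T=1$ is an equilibrium for all $\lambda$. Moreover, $\mathsf a(m_*,\lambda)=\mathsf a_0\lambda_2$ with $\mathsf a_0\neq0$.
\item[(ii)] The only nonnegative integer eigenvalues of $D\sF(m_*,0)$ are $0$ and $2$. They are simple, with eigenvectors $\mathsf e,\mathsf v\in\Sigma$. The second eigenvalue has nonzero derivative in $\lambda_1$.
\item[(iii)] There is an even holomorphic solution $m_0(\eta)=m_*+\eta^2\mathsf v+\cdots$ of $\eta m_0'=\sF(m_0,0)$ in $\Sigma\cap\{U=0\}$. As $\eta\to\infty$ along the real axis, it converges to an equilibrium $m_\dagger$ with $T>45$.
\item[(iv)] The point $m_\dagger$ is a hyperbolic sink within $\Sigma\cap\{U=0\}$, and all eigenvalues of $D\sF(m_\dagger,0)$ have real part less than $0.7$.
\end{enumerate}
\end{lemma}

Let $T_+>45$ be the supremum of the temperature along this orbit.

\subsection{The kernel}

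All remaining parameters are functions of one large number $M$:
\begin{gather*}
\delta=10^{-4},\qquad\Lambda=M^4,\qquad\kappa=M^{-0.93+\delta},\qquad\vartheta=M^{-0.3},\\
\xi_0^2=0.28\,T_+\log M,\qquad R=M^{\log M},\qquad D=R^{1/80}.
\end{gather*}
We call a quantity \emph{negligible} if it is $O(R^{-c})$ for some $c>0$. It remains so after multiplication by any power of $M$. Beam $i=(a,j)$ is centered at $z_ie_3$, where $z_i=(2^aM^2+ja)R$. The fifteen distances $d_{ij}=|z_i-z_j|$ differ from each other by at least $R$.

Let $\chi$ be smooth, even, and nonincreasing on $\R_+$, with $\chi=1$ on $[0,1]$ and $\chi=0$ beyond $1.005$. Let $0\leq\chi_1\in C_c^\infty((0,\infty))$ equal $1$ on $[1/40,40]$. Let $b_\eps$ be the probability density on $\mathbb S^2$ under which $\sin\frac\theta2$ has the law of $\eps Y$. The kernel $B^\lambda$ is the sum of
\begin{align*}
B_{\rm r}&=\tfrac\Lambda{4\pi}\chi(|z|/D)\big(1-\chi(R|z|)\big)&&\text{(relaxation)},\\
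B_{\rm e}&=\textstyle\sum_{i<j}c_{ij}\,\phi(|z|-d_{ij})\,b_{1/4}&&\text{(evaporation)},\\
B_{\rm h}&=\textstyle\sum_{i<j}c_{ij}\,\psi^\lambda(|z|-d_{ij})\,b_{\sigma_0/d_{ij}}&&\text{(heating)},\\
B_{\rm t}&=\textstyle\sum_an_a^{-1}\chi\big(\big||z|-aR\big|-\xi_0\big)\,b_{1/4}&&\text{(trigger)},\\
B_{\rm k}&=\kappa\,\chi_1(|z|/MR)\,b_\vartheta&&\text{(killing)}.
\end{align*}
The trigger acts between the two beams of a group. At temperature $T$ and equal $U_i$, its rate is $M^{-0.07T_+/T+o(1)}$. From \eqref{e.const} we read off
\be\label{e.sizes}
\begin{gathered}
\|\Phi_{\rm reht}\|_{L^1}\lesssim M^4R^2,\qquad\Phi_{\rm et}^{\cos}+\Phi_{\rm et}^{\sin}+|\Gamma_{\rm h}|\lesssim R^{-1},\\
\|\Phi_{\rm k}\|_{L^1}\lesssim\kappa(MR)^3,\qquad\Phi_{\rm k}^{\sin}\lesssim\kappa\vartheta^{-3}=M^{-0.03+\delta},\qquad|\Gamma_{\rm k}|\lesssim\kappa\vartheta^21_{|z|\lesssim MR}.
\end{gathered}
\ee

Let $d(w)$ be the distance from $w$ to the nearest center. The products of $B_{\rm e}$ and $B_{\rm t}$ are born on thin shells, and the next lemma says that transport spreads them out. Write $E_tw=(e^tw_\perp,w_3)$.

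\begin{lemma}\label{l.thin}
Let $\Phi b_{1/4}$ be the term of $B_{\rm et}$ belonging to the distance $d_{ij}$, and let $f(\tau),g(\tau)\geq0$ be supported in $\{d\leq R^{2/3}\}$. Then $Q^+(f,g)$ is supported in $\{|w_\perp|\geq d_{ij}/5\}$, and
\[
\int_{\tau'<\tau} e^{-(\tau-\tau')\cD}Q^+(f,g)\dd\tau'\lesssim d_{ij}^{-3}\sup_{\tau'}\iint\sup_{0\leq t\leq R^{-1/4}}\Phi(E_tp-E_tp_*)f(\tau'+t,E_tp_*)g(\tau'+t,E_tp)\dd p\dd p_*.
\]
\end{lemma}

\begin{proof}
The first claim follows from $\sin\frac\theta2\in[\frac14,\frac12]$. On the support of $Q^+$ we also have $(w-z_ie_3)\cdot(w-z_je_3)=O(d_{ij}R^{2/3})$. Along a characteristic $E_tw$, this quantity increases at the rate $2|w_\perp|^2\gtrsim d_{ij}^2$. The characteristic therefore meets the support only during a time interval of length $O(R^{-1/3})$. On this interval, substitute $E_tp$ and $E_tp_*$ in \eqref{e.carleman} and integrate in $t$ first. The argument of the delta function has $t$-derivative $\gtrsim d_{ij}^2$, and $|p-p_*|\approx d_{ij}$.
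\end{proof}

\subsection{The deviation from Maxwellians}

Let $\cM=\sum_i\cM_i(\cdot-z_ie_3)$, with $m$ in a fixed compact set. Let $\pi u$ list the mass, vertical momentum and energy of the six functions $\chi(|w|/D)u(z_ie_3+w)$, and let $\Pi=\partial_m\cM\,(\pi\partial_m\cM)^{-1}\pi$. Define
\[
\cA_mu=\cD u-Q_{\rm r}(\cM,u)-Q_{\rm r}(u,\cM)-Q_{\rm h}(\cM,u)+Q_{\rm et}^-(\cM,u)+\Lambda\Pi u.
\]
We write $\cA_m=\cD+\nu-\cG$ with $\nu=\Phi_{\rm reht}*\cM$, and we let $|\cG|$ be the sum of the terms of $\cG$ with their kernels replaced by absolute values. For $g=\cM+u$ with $\pi u=0$, equation \eqref{e.beam} is equivalent to
\begin{align}
\dot m&=\sF_M:=(\pi\partial_m\cM)^{-1}\pi\big(Q(g,g)-\cD g\big),\label{e.macro}\\
\dot u+\cA_mu&=\mathcal N+Q_{\rm et}^+(\cM,u)+Q_{\rm eht}(u,\cM)+Q_{\rm reht}(u,u)+Q_{\rm k}(g,g),\label{e.micro}
\end{align}
where $\mathcal N=Q_{\rm reht}(\cM,\cM)-\cD\cM-\partial_m\cM\cdot\sF_M$. Equation \eqref{e.micro} alone implies $\pi\dot u=-\Lambda\pi u$, so its solutions that are bounded as $\tau\to-\infty$ have $\pi u=0$.

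Set $W=\min(\br d,D)^{-200}$ and $\nu_0=\Lambda\chi(d/D)$. Note that $W=R^{-5/2}$ for $d\geq D$. We use the two weights
\[
\sw_1=\Lambda^{-1}W^2+M^{-3}R^{-1/2}W,\qquad\sw_2=\Lambda^{-1}W.
\]
Let $\sw$ be either of them, and let the time interval be $[0,\tau_1]$ or $(-\infty,\tau_1]$. Define $\|u\|=\sup_{\tau,w}|u|/\sw$ and
\[
\|E\|_*=\inf\Big\{\Big\|\frac{E_1}{1+\nu_0}\Big\|+\Big\|\int_{\tau'<\tau}e^{-(\tau-\tau')\cD}E_2\dd\tau'\Big\|:\ |E|\leq E_1+E_2,\ E_1,E_2\geq0\Big\}.
\]

\begin{lemma}\label{l.linear}
Let $m(\tau)$ be real with $|\dot m|\lesssim1$, and let $\lambda$ be real and small. There is a fixed $r_0$ such that the following hold for large $M$ and bounded $u$. On an unbounded time interval, the term $\|u(0)\|$ is omitted.
\begin{enumerate}
\item[(a)] If $u\geq0$ and $(\partial_\tau+\cD+\nu-|\cG|)u\leq E$ on $\{d>r_0\}$, then $\|u\|\lesssim\|u1_{d\leq r_0}\|+\|u(0)\|+\|E\|_*$.
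\item[(b)] If $\dot u+\cA_mu=E$, then $\|u\|\lesssim\|u(0)\|+\|E\|_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for $j,j'\in\{1,2\}$,
\be\label{e.Qr}
Q_{\rm r}^\pm(W^j,W^{j'})\lesssim(1+\nu_0)W^{\min(j,j')}.
\ee
For $d\geq4D$, this holds because $\Lambda D^3R^{-5/2}\leq1$. For $d\leq4D$, move the nearest center to the origin, and let $p_*$ be the slower incoming particle. If $|p_*|\leq\sqrt D$, then $|z|\geq d-\sqrt D$, so $\Phi_{\rm r}(z)\leq\nu_0+o(1)$. Otherwise the weight of $p_*$ is at most $C\Lambda^{-1}\br{p_*}^{-4}$. In both cases Lemma \ref{l.maxwell}(a) bounds the gain term. The same splitting of the collision partner bounds the loss term.

Near beam $i$ we have $\Phi_{\rm r}*\cM=\rho_i\nu_0+o(1)$. When $|p_*|\leq\sqrt D$, the other particle satisfies $W^j(p)\leq8\br p^{-200j}$, since $1.005^{400}<8$. Lemma \ref{l.maxwell}(b) therefore gives
\[
2Q_{\rm r}^+(\cM,\sw)\leq\big(\tfrac15\rho_i\nu_0+o(1)\big)\sw\qquad\text{for }d\geq r_0.
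\]
The terms of $|\cG|\sw$ that come from $Q_{\rm r}^-(\cdot,\cM)$ and $\Lambda\Pi$ carry a Gaussian factor, so together they obey the same bound if $r_0$ is large. Heating collisions move a particle by $O(1)$, so \eqref{e.sizes} gives $\cD\sw-Q_{\rm h}(\cM,\sw)\geq(1-o(1)-C1_{d\leq D})\sw$. Altogether,
\[
(\cD+\nu-|\cG|)\sw\gtrsim(1+\nu_0)\sw\quad\text{for }d\geq r_0,\qquad(\nu+|\cG|)\sw\lesssim(1+\nu_0)\sw\quad\text{everywhere}.
\]
By the second bound, subtracting a Duhamel integral from $u$ reduces both claims to the case $E_2=0$. The first bound and the comparison principle then give (a).

Suppose that (b) fails along a sequence $M\to\infty$. Normalize so that $\|u\|=\Lambda$, while $\|u(0)\|+\|E\|_*=o(\Lambda)$. Then $|u|\leq2W$, and by (a) there are points $(\tau_M,w_M)$ with $d(w_M)\leq r_0$ at which $|u|\gtrsim1$. Center at the nearest beam, use the time variable $t=\Lambda(\tau-\tau_M)$, and extend $u$ by zero before the initial time. Any weak-$*$ limit solves
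\[
\partial_tu=\QM(\cM_i,u)+\QM(u,\cM_i)-\Pi u,\qquad t\leq0.
\]
Its mass, momentum and energy are bounded and decay exponentially, so they vanish. The limit is then zero, by Lemma \ref{l.maxwell}(c). On the other hand, Duhamel's formula gives
\[
u(\tau_M,w_M)=\int_{-\infty}^0e^{\rho_it}\Big(2\QM^+(\cM_i,u)-\cM_i\int u-\Pi u\Big)(t,E_{t/\Lambda}w_M)\dd t+o(1),
\]
where $u$ is restricted to $|w|\leq D$. By \eqref{e.carleman}, this pairs $u$ with kernels that converge in $L^1(\br w^{-200}\dd w\dd t)$ along a subsequence. It therefore tends to zero, a contradiction.
\end{proof}

We next bound the right-hand side of \eqref{e.micro}. We claim that
\be\label{e.sources}
\|\mathcal N\|_*\lesssim1+|\sF_M|,\qquad\|Q_{\rm et}^+(\cM,\sw)\|_*+\|Q_{\rm eht}^\pm(\sw,\cM)\|_*+\|Q_{\rm reht}^\pm(\sw,\sw)\|_*\lesssim M^{-1}.
\ee
For $\sw=\sw_1$, the first bound requires $m$ to be in a small (complex) neighborhood of $m_*$.

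To check this, split $\sw$ into its \emph{core} $\sw1_{d\leq D}$, of mass $O(\Lambda^{-1})$, and a constant, which is at least $(MR)^{-3}$. Terms with a constant in one argument are handled by \eqref{e.const} and \eqref{e.sizes}. The terms $Q_{\rm r}^\pm$ are covered by \eqref{e.Qr} and $Q_{\rm r}(\cM_i,\cM_i)=0$. Losses and heating collisions caused by the core have rate $O(\Lambda^{-1})$, and Gaussians are $\lesssim(1+\nu_0)\sw$. There remains $Q_{\rm et}^+$ between cores and Maxwellians, to which Lemma \ref{l.thin} applies. It gives $\Lambda^{-1}R^{-3}$ if one argument is a core, and $(M^2R)^{-3}$ for $Q_{\rm e}^+(\cM,\cM)$. For $Q_{\rm t}^+(\cM,\cM)$ it gives $R^{-3}$ times the trigger rate. Near $m_*$ this rate is $O(M^{-3})$, because $0.07\cdot45>3$.

No collision of $B_{\rm k}$ joins two cores. The same splitting therefore gives, for $\sw=\sw_1$,
\be\label{e.ksource}
\Phi_{\rm k}*(|\cM|+\sw)\lesssim\kappa,\qquad\|Q_{\rm k}^\pm(|\cM|+\sw,|\cM|+\sw)\|_*\lesssim M^{-0.02}.
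\ee
Finally, consider two particles in the cores of beams $i$ and $j$, with coordinates $w$ and $w_*$ relative to the centers. Up to negligible errors, $|z|-d_{ij}=\epsilon_{ij}(w_3-w_{*3})$, and the jumps of $B_{\rm h}$ are those of $\mathcal J$. By the conservation laws, $\pi Q_{\rm r}(g,g)$ is negligible as well. Hence, if $|u|\lesssim\sw_2$,
\be\label{e.FM}
\sF_M=\sF(m,\lambda)+\sF_{\rm t}(m)+O\big(\Lambda^{-1}+|\pi Q_{\rm k}(g,g)|\big).
\ee
Here $\sF_{\rm t}$ is the analogue for $B_{\rm t}$ of the evaporation term in $\sF$. It is tangent to $\Sigma$, has no $U$-component on $\Sigma$, is $o(1)$ in $C^1$, and is $O(M^{-3})$ near $m_*$.

\subsection{The solution near $\eta=0$}

We solve \eqref{e.macro}--\eqref{e.micro}, with $\partial_\tau=\eta\partial_\eta$, in bounded holomorphic functions on a small fixed disc $|\eta|<\eta_0$. We use the weight $\sw_1$.

Take $m=m_*$ and $\lambda=0$ in Lemma \ref{l.linear}(b), and apply it to $u=e^{-\tau\cA}u_0$ and to $\tau u$. This shows that the semigroup $e^{-\tau\cA}$ decays exponentially. The formula $\int_0^\infty e^{-\tau\cA}E(e^{-\tau}\eta)\dd\tau$ therefore inverts $\eta\partial_\eta+\cA$, with a bound from $\|\cdot\|_*$ to $\|\cdot\|$ that is uniform in $M$.

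Now let $m(\eta)$ and $\lambda$ range over a small fixed complex neighborhood of $(m_*,0)$. This changes $\cA$ by an operator of small norm. By \eqref{e.sources}, \eqref{e.ksource} and the contraction principle, \eqref{e.micro} has a unique solution $u=u[m,\lambda]$ with $\|u\|\lesssim1$. It is continuous in $w$ and holomorphic in $(m,\lambda)$. By \eqref{e.FM},
\be\label{e.FM2}
\sF_M=\sF(m,\lambda)+O(M^{-0.9}).
\ee

Because of \eqref{e.I}, we need one more order at $\eta=0$. Let $\mathsf a_M=\Lambda\,\mathsf I(m)\cdot\sF_M|_{\eta=0}$, which is a function of $(m(0),\lambda)$. Compression, relaxation, heating and killing contribute negligibly to it. For killing, this is because $\pi u=0$ and the rate is constant on each core up to a negligible error. In the evaporation and trigger terms, the Maxwellians contribute nothing, as in \eqref{e.I}, and the part quadratic in $u$ is $O(\Lambda^{-1})$. The part linear in $u$ is, after an integration by parts,
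\[
\sum_i\int_{|w|\leq D}\Lambda u(0,z_ie_3+w)\big(\partial_3\nu_i-T_i^{-1}(w_3-U_i)\nu_i\big)\dd w+o(1).
\]
For real parameters, any weak-$*$ limit of $\Lambda u(0,z_ie_3+\cdot)$ solves \eqref{e.CE}, so it equals $G_i$ by Lemma \ref{l.maxwell}(c). By Vitali's theorem, $\mathsf a_M\to\mathsf a$ locally uniformly.

Equation \eqref{e.macro} is equivalent to
\be\label{e.reduced}
\eta m'-\sF_M-\mathsf a_M\mathsf e=0,
\ee
as one sees by applying $\mathsf I$ at $\eta=0$. We consider it on the space of holomorphic functions with $m$ and $\eta m'$ bounded. We also fix $U_1(0)$ and the $\mathsf v$-component of $m''(0)$ to be those of $m_0$. As $M\to\infty$, the left-hand side converges, together with its derivative, to $\eta m'-\sF-\mathsf a(m(0),\lambda)\mathsf e$. This limit vanishes at $(m_0,0)$.

The linearization of the limit problem is Fredholm of index zero. Let $(\sum_jm_j\eta^j,\lambda')$ be in its kernel, and compare powers of $\eta$, using Lemma \ref{l.ode}(i)--(ii). At order $0$, applying $\mathsf I$ shows that the variation of $\mathsf a$ vanishes. The constant coefficient is then parallel to $\mathsf e$, so it is zero, and $\lambda_2'=0$. At order $1$ we get $m_1=0$. At order $2$, solvability gives $\lambda_1'=0$, and the normalization gives $m_2=0$. All higher coefficients vanish as well.

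By the implicit function theorem, \eqref{e.reduced} has a real solution $(m,\lambda_*)$ that converges to $(m_0,0)$, and its linearization is invertible. We set $H=\cM+u$. On the quotient by $\Sigma$, the matrix $D\sF(m_*,0)$ has no nonnegative integer eigenvalue. For $\eta_0$ small, \eqref{e.FM2} therefore implies
\be\label{e.dist}
\operatorname{dist}(m(\eta),\Sigma)\lesssim M^{-0.9}.
\ee

This already proves Proposition \ref{p.key}(ii). Indeed, a solution of the linearized equation extends to $|\eta|<\eta_0$ by the linear flow. We can write it as $\partial_m\cM\cdot\tilde m+\tilde u$ with $\pi\tilde u=0$, and then $(\tilde m,\tilde u,\lambda')$ solves the linearization of \eqref{e.macro}--\eqref{e.micro}. The second equation determines $\tilde u$. Taking $\mathsf g$ to be the two normalizations, applied to $\tilde m$, gives the claim.

For real $\eta$ we have $H>0$ on $\{d\leq r_0\}$. The negative part $H_-$ satisfies the hypothesis of Lemma \ref{l.linear}(a) with $\|E\|_*\lesssim M^{-0.02}\|H_-\|$, by \eqref{e.sources} and \eqref{e.ksource}. Hence $H\geq0$. As in the proof of Theorem \ref{t.profile}, collisions with $|z|=1$ make $Q^+(H,H)$ positive everywhere at $\eta=0$. Duhamel's formula then gives $H>0$.

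Finally, the number $\alpha=\limsup_{|w|\to\infty}\sup_\eta|H|$ is $\lesssim(MR)^{-3}$. Since $H=\cT Q(H,H)$, it satisfies $\alpha\leq2\|\Phi\|_{L^1}\alpha^2\lesssim\kappa\alpha$. Thus $\alpha=0$.

\subsection{Extinction of the beams}

Let $g\geq0$ be the solution of \eqref{e.beam} with $g(0)=H(\pm\eta_0/2,\cdot)$.

\begin{lemma}\label{l.extinct}
For large $M$, the solution $g$ is global and $\|g(\tau)\|_{L^\infty}\to0$.
\end{lemma}

This completes the proof of Proposition \ref{p.key}. Indeed, fix a large $M$. The flow of \eqref{e.beam} on complex-valued $C_0(\R^3)$ is holomorphic, and $0$ is exponentially stable. Its basin is therefore open and contains $H(\eta,\cdot)$ for $\eta$ near $\pm\eta_0/2$. The flow extends $H$ to a domain of the required form.

\begin{proof}[Proof of Lemma \ref{l.extinct}]
In this proof, $\|\cdot\|_p$ is the norm of $L^p(\R^3)$. Write $m_0(\tau)$ for $m_0(\eta_0e^\tau/2)$. Choose a fixed interval $I\subset[\tau_0,\tau_0+1]$ on which its temperature satisfies $0.07T_+/T<0.07+\delta/8$. Set
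\[
\tau_1=(1-2\delta)\log M,\qquad\tau_2=\tau_0+\log M+1,\qquad N=M^{3\delta},\qquad\ell(\tau)=\|(\Phi_{\rm k}+\Phi_{\rm k}^{\cos})*g\|_\infty.
\]
Split $g=\gc+h$ into nonnegative cold and hot parts by setting $\gc(0)=g(0)1_{d\leq D}$ and
\begin{align}
(\partial_\tau+\cD+\Phi*g)\gc&=Q_{\rm r}^+(\gc,\gc+2h)+Q_{\rm h}^+(g,\gc),\label{e.cold}\\
(\partial_\tau+\cD+\Phi*g)h&=Q_{\rm r}^+(h,h)+Q_{\rm ehtk}^+(g,h)+Q_{\rm etk}^+(g,\gc).\label{e.hot}
\end{align}
Thus $h(0)\lesssim(MR)^{-3}$. We make the bootstrap assumptions
\begin{align}
&\|\gc\|_1+\ell\leq N,\qquad\|h\|_\infty\leq MR^{-3},\qquad|\Gamma_{\rm k}|*g\leq M^{-\delta}&&\text{for }\tau\leq\tau_2,\label{e.B1}\\
&g=\cM+u,\qquad\pi u=0,\qquad|m-m_0|\leq\delta_1,\qquad|u|\leq C_1\sw_2&&\text{for }\tau\leq\tau_1,\label{e.B2}
\end{align}
with $\delta_1$ small and $C_1$ large. Steps 1--3 improve these bounds, so they hold on the stated intervals.

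\smallskip\noindent\emph{Step 1: the cold gas stays near the centers.} By \eqref{e.B1}, the rate $\Phi_{\rm reht}*h$ is negligible, and \eqref{e.prop} gives $\|g\|_\infty\leq\exp(M^C)$. Test \eqref{e.cold} with $\varphi=1$ or with $\varphi=\exp(e^{-\tau}d/\sqrt R)$. The collisions on the right-hand side move particles by $O(D)$, so in both cases
\be\label{e.coldmass}
\frac{\rm d}{{\rm d}\tau}\int\gc\varphi\leq\int(1+R^{-c}-\Phi_{\rm k}*g)\,\gc\varphi.
\ee
The mass of $\gc$ in $\{d>R^{2/3}\}$ is therefore at most $\exp(-R^{1/7})$. By \eqref{e.const}, the contribution of this tail to $Q_{\rm etk}^+(\gc,\gc)$ is smaller than any power of $R$ in $L^1\cap L^\infty$, and we omit it below. In particular, we omit $Q_{\rm k}^+(\gc,\gc)$. By \eqref{e.B2} and the choice of $\xi_0$,
\be\label{e.flux}
\|Q_{\rm t}^+(\gc,\gc)\|_1\leq M^{-0.07+\delta/2}\quad\text{for }\tau\leq\tau_1.
\ee
For $\tau\in I$, each group contributes at least $M^{-0.07-\delta/4}$ to this norm.

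\smallskip\noindent\emph{Step 2: the hot gas.} Fold $B_{\rm r}$ in \eqref{e.hot}, and regard that equation as linear in the second argument, with source $Q_{\rm etk}^+(g,\gc)$. By \eqref{e.prop}, \eqref{e.sizes} and \eqref{e.B1}, its propagator $\mathcal U$ has norm at most $e^t$ on $L^1$ and $2e^{-t}$ on $L^\infty$. It is thus bounded on $L^2$. Write $h=h_0+h_{\rm e}+h_{\rm t}+h_{\rm k}$, where the four terms are generated by $h(0)$, $Q_{\rm e}^+(\gc,\gc)$, $Q_{\rm t}^+(\gc,\gc)$ and $Q_{\rm etk}^+(h,\gc)$.

Let $j$ solve $(\partial_\tau+\cD+2)j=Q_{\rm t}^+(\gc,\gc)$ with $j(0)=0$. Then $\|j\|_1\lesssim N^2$. The right-hand side of \eqref{e.cold} has mass at most $M^C$, so $\int\sup_{t\leq R^{-1/4}}\gc(\tau+t,E_tp)\dd p\lesssim N$. Lemma \ref{l.thin} now gives $\|j\|_\infty\lesssim N^2R^{-3}$. The difference $h_{\rm t}-j$ is generated under $\mathcal U$ by a source that is at most $2j+Q_{\rm r}^+(h,j)+Q_{\rm ehtk}^+(g,j)$. This is $\lesssim N^3$ in $L^1$ and $\lesssim N^3R^{-3}$ in $L^\infty$.

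The same argument applies to $h_{\rm e}$, with $M^2R$ in place of $R$. By \eqref{e.sizes}, the source of $h_{\rm k}$ is $\lesssim N^2$ in $L^1$ and at most $M^{-0.02}\|h\|_\infty$ in $L^\infty$. We conclude that
\be\label{e.hotbounds}
\|h_0+h_{\rm e}\|_\infty\lesssim(MR)^{-3},\qquad\|h\|_\infty\lesssim N^3R^{-3},\qquad\|h_{\rm t}+h_{\rm k}\|_2\lesssim N^4R^{-3/2}.
\ee
Since $\|\Gamma_{\rm k}\|_2\lesssim M^{-0.03+\delta}R^{3/2}$, it follows that $|\Gamma_{\rm k}|*g\leq M^{-0.02}$.

Let $\mu=\|h_{\rm t}+h_{\rm k}\|_1$. Then $\ell\lesssim\kappa(N+\mu)$ and $\dot\mu\leq\mu+\|Q_{\rm t}^+(\gc,\gc)\|_1+C\kappa N(N+\mu)$. Use \eqref{e.flux} up to time $\tau_1$, and the bound $CN^2$ afterwards. This gives $\mu\lesssim M^{-0.07+\delta/2}e^\tau$, and hence
\be\label{e.ell}
\ell\lesssim M^{-0.9}+M^{-1+3\delta/2}e^\tau.
\ee
In particular, $\ell\lesssim M^{-\delta/2}$ up to time $\tau_1$, and $\ell=o(N)$ up to time $\tau_2$.

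\smallskip\noindent\emph{Step 3: the beams follow the model.} Let $\tau\leq\tau_1$. We have $|Q_{\rm k}(g,g)|\leq\ell g+M^CR^{-3}$. Lemma \ref{l.linear}(b) and \eqref{e.sources}, with the weight $\sw_2$, give $|u|\leq C\sw_2$ with $C$ independent of $C_1$. By \eqref{e.FM},
\[
\dot m=\sF(m,\lambda_*)+\sF_{\rm t}(m)+O(\Lambda^{-1}+\ell).
\]
The first two terms are tangent to $\Sigma$. By Lemma \ref{l.ode}(iv), \eqref{e.dist} and \eqref{e.ell},
\[
\operatorname{dist}(m,\Sigma)\lesssim M^{-0.9}e^{0.7\tau}+M^{-1+3\delta/2}e^\tau.
\]
The supremum and the integral of this bound over $[0,\tau_1]$ are both $o(1)$. It follows that $U_i=o(1)$. Since $m_0$ converges to a sink, we get $m-m_0=o(1)$. Lastly, \eqref{e.coldmass} gives $\|\gc\|_1\lesssim e^{\tau_2-\tau_1}=o(N)$ up to time $\tau_2$. This closes the bootstrap.

\smallskip\noindent\emph{Step 4: the pulse destroys the beams.} Let $h'$ be the part of $h_{\rm t}$ emitted by group $a$ during $I$, and let $\mu_0$ be the integral over $I$ of $e^{-\tau}$ times the emission rate. Then $\mu_0\gtrsim M^{-0.07-\delta/4}$ and $\|h'\|_1\leq\mu_0e^\tau$. Test the equation for $h'$ with
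\[
\varphi=\chi_2(|w_\perp|/\varrho)\,\chi\big((w_3-z_{(a,0)})/4\varrho\big),\qquad\varrho=Re^{\tau-\tau_0},
\]
where $0\leq\chi_2\leq1$ is smooth, equals $1$ on $[1/15,2]$, and is supported in $[1/30,3]$. This function equals $1$ on the support of the source and does not decrease along characteristics. Collisions of $B_{\rm k}$ change it at a rate $\lesssim\ell\min(1,\vartheta Me^{-\tau})$, which is $\lesssim M^{-0.29}$ by \eqref{e.ell}. The number of other collisions is negligible, because $\int h'\,\Phi_{\rm reht}*\gc=\int\gc\,\Phi_{\rm reht}*h'$. Hence $\int h'\varphi\geq\frac12\mu_0e^\tau$ after the interval $I$.

For $\tau\in[\tau_2-1,\tau_2]$, the support of $\varphi$ lies at distance between $MR/40$ and $40MR$ from every point within $R^{2/3}$ of the two centers of the group. Thus
\[
\Phi_{\rm k}*g\gtrsim\kappa\mu_0M\gtrsim M^{3\delta/4}\qquad\text{on }\{d\leq R^{2/3}\}.
\]
Since $\log R=(\log M)^2$, \eqref{e.coldmass} shows that $\|\gc(\tau_2)\|_1$ is smaller than any power of $R$.

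\smallskip\noindent\emph{Step 5: convergence to the vacuum.} Fold $B_{\rm r}$ in \eqref{e.carleman} and integrate first in $p$. Both $|z|$ and $|w-p_*|$ are $\gtrsim1/R$, and the inner integral is a Radon transform. This transform maps $L^{4/3}(\R^3)$ to $L^4(\mathbb S^2\times\R)$, by \cite{OS}. Therefore
\[
\|Q_{\rm r}^+(\gc,\gc)\|_4\lesssim\Lambda R^2D^{1/2}\|\gc\|_1\|\gc\|_{4/3}\leq R^3\|\gc\|_4^{1/3}.
\]
By \eqref{e.const}, $\|Q_{\rm r}^+(\gc,h)\|_4$ is a negligible multiple of $\|\gc\|_4$. By \eqref{e.prop}, the propagator of the rest of \eqref{e.cold} is bounded on $L^4$. It follows that $\|\gc\|_4\leq R^5$ up to time $\tau_2$. Interpolating with Step 4, we find that $\gc(\tau_2)$ is smaller than any power of $R$ in $L^2\cap L^3$.

By \eqref{e.hotbounds}, we can now write $g(\tau_2)=g'+g''$, where
\[
\|g'\|_2\lesssim N^4R^{-3/2},\qquad\|g'\|_3\leq1,\qquad\|g''\|_\infty\lesssim(MR)^{-3}.
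\]
For the full folded kernel, $\|\Gamma\|_2\lesssim M^{-0.03+\delta}R^{3/2}$, $\|\Gamma\|_{3/2}\leq R^3$ and $\|\Gamma\|_1\lesssim\kappa(MR)^3$. Evolve $g'$ and $g''$ by the linear equation with coefficient $g$. As long as $\int_{\tau_2}^\tau\|\Gamma*g\|_\infty\leq1$, interpolation in \eqref{e.prop} gives
\[
\|\Gamma*g(\tau_2+t)\|_\infty\lesssim\min\big(M^{-0.02},R^3e^{-t/3}\big)+\kappa e^{-t}.
\]
The integral of this over $t>0$ is $\lesssim M^{-0.02}\log R=o(1)$. The condition thus holds for all time, and \eqref{e.prop} shows that $\|g\|_\infty$ decays like $e^{-\tau}$.
\end{proof}

\appendix
\section{The system of ODEs: Lemma \ref{l.ode}}\label{s.ode}

Let $P(U,\Theta)$ and $\Psi(U,\Theta)$ be the averages of $\phi$ and of $\frac13\sigma_0^2\,\mathbb E[Y^2]\,\psi^\lambda$ against the Gaussian with mean $U$ and variance $\Theta$. Taking moments of $\mathcal E_i$ gives
\begin{gather*}
\dot\rho_i=\rho_i\Big(1-\sum_jc_{ij}\rho_jP\Big),\qquad\dot U_i=-T_i\sum_jc_{ij}\rho_j\epsilon_{ij}\partial_UP,\\
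\dot T_i=\tfrac43T_i-\sum_jc_{ij}\rho_j\big(\tfrac23T_i^2\partial_\Theta P-\Psi\big),
\end{gather*}
where $P$ and $\Psi$ are evaluated at $(\epsilon_{ij}(U_i-U_j),T_i+T_j)$.

\smallskip\noindent\emph{An explicit case.} First take $\phi=\xi^{10}$, and let $\psi$ be a multiple of $\delta_{\xi_1}+\delta_{-\xi_1}$, where $\xi_1^2=4e_0$ and $e_0=155/6$. Then $P(0,\Theta)$ is proportional to $\Theta^5$. On $\Sigma$, write $\rho_i=n_i\rho$, $r=\log\rho$, $y=\log T$ and $P=P(0,2T)$. For a suitable multiple,
\be\label{e.plane}
\dot r=1-\rho P,\qquad\dot y=\tfrac43-\rho P\,\mathsf N,\qquad\mathsf N=\tfrac53-\tfrac13T^{-13/2}e^{e_0(1-1/T)}.
\ee
The function $\mathsf N$ decreases to a negative minimum at $T_1=2e_0/13$ and then increases to $5/3$. It equals $4/3$ at $T=1$ and at one other point $T_\dagger$. Since $\frac{44}{45}e_0>25>\frac{13}2\log45$, we have $T_\dagger>45$. These two values give $m_*$ and $m_\dagger$.

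The eigenvalues of $A$ are $\alpha\in\{1,\frac13,-\frac19,-\frac29,-\frac13,-\frac23\}$. On the corresponding eigenspace, the linearization at either equilibrium acts on $U$ by $-5(1-\alpha)$, and on $(r,y)$ by
\[
\begin{pmatrix}-\alpha&-\frac52(1+\alpha)\\-\frac43\alpha&-2+(1+\alpha)\beta\end{pmatrix},\qquad\beta=\frac{2e_0/T-41}{12}.
\]
The characteristic polynomial is $p_\alpha(\mu)=(\mu+\alpha)(\mu+2-(1+\alpha)\beta)-\frac{10}3\alpha(1+\alpha)$. At $m_*$ we have $\beta=8/9$ and
\[
p_\alpha(0)=-\tfrac29\alpha(10+19\alpha),\quad p_\alpha(1)=\tfrac{19}9(1+\alpha)(1-2\alpha),\quad p_\alpha(2)=\tfrac29(1-\alpha)(28+19\alpha).
\]
Moreover, $p_\alpha$ is increasing for $\mu\geq2$. The only nonnegative integer root is thus $\mu=2$, for $\alpha=1$. It moves with $\beta$, and $m_*$ is a saddle of \eqref{e.plane}.

At $m_\dagger$ we have $\beta<-13/4$, so the trace is negative. If $\alpha>0$, then $p_\alpha(0)>0$. If $\alpha<0$, then $p_\alpha(\mu)>0$ for $\mu\geq-\alpha$. This gives (iv).

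Now follow the unstable branch of $m_*$ on which $T$ increases. While $\mathsf N<4/3$, the derivative $\dot y$ cannot vanish: at its first zero we would have $\rho P>1$ and $\ddot y=-\frac43\dot r>0$. The orbit therefore enters the invariant region $\{T\geq T_1\}$.

It stays bounded there. Indeed, $r$ is bounded above. The quantity $x=\log(\rho P)$ is bounded below, because $\dot x\geq\frac{23}3-\frac{28}3e^x$. Where $\mathsf N>3/2$, the quantity $y-\frac32r$ decreases. Together these facts bound $y$ from above, and then $r$ from below.

In this region, the vector field \eqref{e.plane} divided by $P$ has divergence $-\rho-\frac{20}{3P}-\rho\,\partial_y\mathsf N<0$. By Dulac's criterion and the Poincar\'e--Bendixson theorem, the orbit converges to $m_\dagger$. Taking $\eta^2$ as the linearizing coordinate on the analytic unstable manifold gives (iii).

\smallskip\noindent\emph{Smoothing.} Replace $\phi$ by $\xi^{10}\chi(\xi/L)$ with $L$ large. Replace $\psi$ by two narrow bumps, plus a small function that is positive on the supports of $\psi_1$ and $\psi_2$. Adjust the amplitude and position of the bumps so that $T=1$ is still an equilibrium with eigenvalue $2$. The other properties above persist under small $C^1$ changes of the vector field. Choose $\psi_1$ so that, at $(U,\Theta)=(0,2)$, its Gaussian average vanishes but the $\Theta$-derivative of this average does not. Then $\lambda_1$ changes $\beta$ without moving $m_*$, which gives (ii). These choices can be made for any given $\sigma_0$ and $\psi_2$.

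\smallskip\noindent\emph{The thrust.} At $m_*$, all the $\nu_i$ equal the same even function $\nu$. Only the part of $G_i$ that is odd in $w_3$ contributes to $\mathsf a$. Let $\mathsf m$ be the standard Gaussian, let $\mathcal L$ be the nonnegative linearized operator of $\QM$ on $L^2(\mathsf m)$, and let $\bar\psi_2(w_3)$ be the convolution of $\psi_2$ with the standard Gaussian. Then $\mathsf a=\mathsf a_0\lambda_2$, where
\[
\mathsf a_0=-\rho\sum_{i,j}A_{ij}\epsilon_{ij}\,\Big\langle\mathcal L^{-1}\Big[\bar\psi_2\,\frac{\mathcal J\mathsf m-\mathsf m}{\mathsf m}\Big],\,w_3\nu-\nu'\Big\rangle,\qquad\sum_{i,j}A_{ij}\epsilon_{ij}=\frac23.
\]
Take $\psi_2=\xi\chi(\xi/L')$. As $L'\to\infty$ and $\sigma_0\to0$, the function in square brackets, divided by $\sigma_0^2$, converges in $L^2(\mathsf m)$ to a positive multiple of $w_3(|w_\perp|^2-2)$.

The operator $\mathcal L$ preserves Hermite degrees. The component of $w_3\nu-\nu'$ of degree three is $\rho\,\partial_\Theta P(0,2)\,(w_3^3-3w_3)$, and its coefficient is positive. The functions $X_1=w_3(|w|^2-5)$ and $X_3=w_3^3-\frac35w_3|w|^2$ are orthogonal, with squared norms $10$ and $12/5$. They are eigenfunctions of $\mathcal L$ with eigenvalues $1-4\int_0^1c^4P_l(c)\dd c$, where $P_l$ is the Legendre polynomial and $l=1,3$; see \cite{Bob}. These eigenvalues are $1/3$ and $3/4$. Since
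\[
w_3(|w_\perp|^2-2)=\tfrac25X_1-X_3,\qquad w_3^3-3w_3=\tfrac35X_1+X_3,
\]
we obtain $\langle\mathcal L^{-1}[w_3(|w_\perp|^2-2)],w_3^3-3w_3\rangle=\frac{12}5(3-\frac43)=4$. Hence $\mathsf a_0\neq0$ for $L'$ large and $\sigma_0$ small, which gives (i). \qed

\end{document}
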